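\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\pen}{pen}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\hgain}{\mathsf{split}}
\newcommand{\vgain}{\mathsf{swap}}
\newcommand{\exc}{\mathsf{exc}}
\newcommand{\irr}{\mathsf{irr}}

\title{\bf A Near-Tight Lower Bound for\\ Directed Low-Diameter Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
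\maketitle

\begin{abstract}
\noindent
A directed Low-Diameter Decomposition (LDD) with loss $L$ removes each unit-length edge with probability at most $L/D$ and leaves only strongly connected components of weak diameter at most $D$. Bringmann, Fischer, Haeupler and Latypov [ICALP '25] achieved loss $O(\log n\log\log n)$. The best known lower bound has been $\Omega(\log n)$, inherited from undirected graphs.

We prove that some directed graphs require loss
\[
  \Omega\left(\frac{\log n\log\log n}{\log\log\log n}\right).
\]
This rules out loss $O(\log n)$, separates directed from undirected LDDs, and determines the optimal loss up to a factor $O(\log\log\log n)$. The same lower bound holds for the integrality gap of the cycle relaxation of Directed Feedback Vertex Set. Hence Seymour's 1995 bound on this gap is also tight up to a triply logarithmic factor.

The proof encodes an online partitioning problem in a directed graph of large girth. Its core is a direct-sum lemma: an online partition can save only a constant factor by sharing its boundaries between different scales.
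\end{abstract}

\section{Introduction}\label{sec:intro}
Many graph algorithms start by deleting a few edges so that what remains has small diameter. In undirected graphs, the price of this step is known to be a factor $\Theta(\log n)$~\cite{Awe85,Bar96}. In directed graphs the step is just as useful; for example, it drives the near-linear time algorithm for shortest paths with negative lengths~\cite{BNW22}. However, the best directed constructions pay an extra factor $\log\log n$, which goes back to Seymour's work on feedback sets~\cite{Sey95}. We show that almost all of this factor is necessary.

\subsection{Low-Diameter Decompositions}
We use the definition of~\cite{BNW22,BFHL25}.

\begin{definition}[Directed Low-Diameter Decomposition]\label{def:ldd}
Let $G$ be a directed graph with positive edge lengths and let $D\ge1$. An \emph{LDD with loss $L$} is a random edge set $S$ such that:
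\begin{itemize}
\item $d_G(u,v)\le D$ whenever $u$ and $v$ are strongly connected in $G\setminus S$, and
\item $\Pr(e\in S)\le L\cdot\len(e)/D$ for every edge $e$.
\end{itemize}
\end{definition}

This is the weak version, with distances measured in $G$. A lower bound for it also applies to the strong version, where they are measured in $G\setminus S$.

\paragraph{Question 1: What Is the Optimal Loss?}
Bernstein, Nanongkai and Wulff-Nilsen~\cite{BNW22}, building on~\cite{BGW20}, obtained loss $O(\log^2n)$. Bringmann, Fischer, Haeupler and Latypov~\cite{BFHL25} reduced it to $O(\log n\log\log n)$, which left open whether $O(\log n)$ is possible. Li~\cite{Li25} reached the same loss with a simpler and faster algorithm. Haeupler, Hlad\'ik, Wang and Zhang~\cite{HHWZ25} added separation and stronger probability guarantees, again at the same loss, and suggested that the factor $\log\log n$ might be necessary. Better bounds are known for graphs of small pathwidth~\cite{AF26}. To our knowledge, no lower bound above $\Omega(\log n)$ was known.

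\paragraph{Question 2: How Good Are Fractional Feedback Sets?}
Let $\tau(H)$ be the minimum number of nodes that meet all cycles of a directed graph $H$. Let $\tau^*(H)$ be the fractional relaxation: the minimum total weight of nonnegative node weights under which every cycle weighs at least $1$. Seymour~\cite{Sey95} proved that $\tau=O(\tau^*\log\tau^*\log\log\tau^*)$, and his paper contains examples with $\tau=\Omega(\tau^*\log\tau^*)$. His argument underlies the approximation algorithms of Even, Naor, Schieber and Sudan~\cite{ENSS98}. Here, too, it was open whether the doubly logarithmic factor is needed.

\section{Results and Technical Overview}\label{sec:overview}
We answer both questions up to a triply logarithmic factor. Write
\[
  \Lambda(n)=\frac{\log n\cdot\log\log n}{\log\log\log n}.
\]

\begin{theorem}\label{thm:ldd}
For every sufficiently large $n$ there are a directed graph with unit edge lengths and at most $n$ nodes, and a parameter $D$, for which every LDD has loss $\Omega(\Lambda(n))$.
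\end{theorem}

\begin{theorem}\label{thm:fvs}
For every sufficiently large $n$ there is a directed graph $H$ with at most $n$ nodes and $\tau(H)/\tau^*(H)=\Omega(\Lambda(n))$. For these graphs $\tau^*\to\infty$ and $\tau=\Omega(\tau^*\Lambda(\tau^*))$.
\end{theorem}

Our progress is thus on the lower bound. We do not reduce the loss achieved in~\cite{BFHL25}; we show that it cannot be reduced by more than a factor $O(\log\log\log n)$. Whether this last factor can be saved remains open. The rest of this section is an informal outline of the proof.

\subsection{From Directed Graphs to Online Labelings}
Our hard graph is built on a product $X$ of subdivided expanders. The factors are indexed by the intervals, called \emph{blocks}, of a $b$-ary hierarchy of depth $k$ on a time axis, where $b=k^{O(1)}$. Every moment lies in one block of each of the $k$ scales. A longer block carries a larger expander with shorter edges. The sizes are balanced so that each scale contributes about $(\log n)/k$ bits to the size of the graph, and so that $k=\Theta(\log\log n/\log\log\log n)$.

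Each expander also has one-way \emph{jumps}, which can only be undone by a long walk. Measure length so that this takes one unit. We add counters that force every directed cycle to jump in $k/2$ of the blocks containing some common moment. These jumps must be undone one after the other, so the girth is $\Omega(k)$.

An LDD with $D$ a little below half the girth must make the graph acyclic. From a topological order we extract an \emph{online labeling} of $X$. This is a sequence of finer and finer partitions, each depending only on the blocks that have already started. It must cut a constant fraction of the expanders before their blocks end.

Cutting the expanders of one scale costs about $(\log n)/k$ per unit of length. If the costs of the scales add up, then the total is about $\log n$, and the loss is about $D\log n=\Omega(k\log n)$.

\subsection{A Direct-Sum Lemma}
The difficulty is to show that the costs do add up. We charge a point only once for being near a boundary, and a slanted boundary can cross the directions of all $k$ scales at once.

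\paragraph{Why Sharing Fails.}
Suppose that a boundary crosses the direction of a long block $B$ and also the direction of a short block $A\subset B$. Changing the $B$-coordinate then shifts this boundary slightly along $A$, which moves a little volume from one part to another. Since the partition is built online, the shifts that belong to different children of $B$ behave like martingale differences, and they nearly cancel. So the label reveals almost nothing about the $B$-coordinate.

\paragraph{Needles.}
Real boundaries can be rough, or can enclose thin slivers. To handle this we maintain a packing of axis-parallel \emph{needles}, each of which crosses a boundary. When we pass to the next scale, the packing can grow in two ways. A needle that crosses a sliver can be split, and needles can be exchanged for more needles in the new direction. If neither operation gains much, K\H{o}nig's theorem matches almost all new crossings to existing needles, and the cancellation above applies. Hence the packing grows at every scale that is really cut. On the other hand, its size is bounded by the cost of the labeling.

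\paragraph{Borrowed Ideas.}
Tracking a bounded monotone quantity across scales is the principle of coarse and quantitative differentiation~\cite{EFW12,LR10,CKN11}. The counters imitate a lexicographic product of directed graphs. We also use random Cayley expanders~\cite{AR94} and min-wise hashing~\cite{Bro97}, and prove the properties of both that we need.

\section{Preliminaries}\label{sec:prelims}
Logarithms are to base $2$, and $\TV$ is the total variation distance.

\paragraph{Parameters.}
Throughout, $k$ is a sufficiently large even integer, $b=k^{20}$ and $T=b^{k-1}$. We also fix an integer $f_1$ with $T^4\le f_1\le T^{11}$. For $j\in[k]$ let
\[
  r_j=b^{k-j+1},\qquad f_j=f_1b^{j-1}.
\]

\paragraph{Blocks.}
We call the elements of $[T]$ \emph{times}. Let $\cB_j$ be the partition of $[T]$ into $b^{k-j}$ intervals of length $b^{j-1}$, the \emph{blocks of scale $j$}. There are at most $2T$ blocks in total, and any two are nested or disjoint. A block of scale $j>1$ contains $b$ blocks of scale $j-1$, its \emph{children}. We write $B_j(\ell)$ for the block of scale $j$ that contains time $\ell$. A block $B$ is \emph{revealed} at time $\ell$ if $\min B\le\ell$.

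\paragraph{Products.}
Suppose that each block $B$ has an undirected graph $Z_B$. On the product $Z=\prod_BZ_B$ of the node sets we use the distance
\[
  \dist(z,z')=\max_{\ell\in[T]}\ \sum_{B\ni\ell}d_{Z_B}(z_B,z'_B),
\]
and we put $N(z)=\{z':\dist(z,z')\le4k\}$. Note that the relation $z'\in N(z)$ is preserved if we overwrite some coordinates of $z$ and $z'$ with common values.

\begin{definition}[Online Labeling]
An \emph{online labeling} of $Z$ is a sequence $c=(c_1,\dots,c_T)$ of functions on $Z$ such that:
\begin{itemize}
\item $c_\ell$ depends only on the blocks revealed at time $\ell$, and
\item $c_\ell(z)=c_\ell(z')$ implies $c_{\ell'}(z)=c_{\ell'}(z')$ for all $\ell'<\ell$.
\end{itemize}
Its \emph{cost}, $\cost(c)$, is the fraction of points $z$ for which $c_T$ is not constant on $N(z)$. For a block $B$ we abbreviate $c_B=c_{\max B}$.
\end{definition}

\paragraph{The Torus.}
Let $Q$ be the product in which every block of scale $j$ has the cycle $\Z_{r_j}$. Then $|Q|\le b^{2kT}\le2^{T^2}$. A \emph{context} for a block $B\in\cB_j$ is an assignment $\xi$ to the coordinates of the blocks that end before $B$ starts or strictly contain $B$. Given $\xi$, the label $c_B$ depends only on the coordinate $t\in\Z_{r_j}$ of $B$ and on the coordinates of the blocks $A\subsetneq B$. Let $P_t$ be the distribution of $c_B$ when $\xi$ and $t$ are fixed and the latter coordinates are uniformly random. We define
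\[
  \bias(B,\xi)=\TV\bigl(\Ex_{0\le t<r_j/2}\,P_t,\ \Ex_{r_j/2\le t<r_j}\,P_t\bigr).
\]
This measures how well the label distinguishes the two halves of the cycle. Let $\bias_j(c)$ be the average over all $B\in\cB_j$ and all contexts, and let $\bias(c)=\frac1k\sum_j\bias_j(c)$.

\section{From Directed Graphs to Online Labelings}\label{sec:reduction}
In this section we construct the hard graph. We then turn any cheap way of making it acyclic into a cheap online labeling of the torus with constant bias.

\subsection{Expanders with Jumps}
A \emph{random wedge} $(e,v,e')$ in a loopless multigraph consists of a uniform edge $e$, a uniform endpoint $v$ of $e$, and a uniform edge $e'$ at $v$. The edge $e'$ is then also uniformly distributed.

The \emph{$\delta$-subdivision} of a multigraph with edge set $E$ is the following graph on $E\times[\delta]$. The points $(e,1),\dots,(e,\delta)$ form a path, whose first and last points are said to lie at the two endpoints of $e$. In addition, any two points that lie at the same endpoint are adjacent.

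\begin{lemma}[Gadget]\label{lem:gadget}
Let $f$ be a sufficiently large integer and let $2\le\delta\le f$ be even. There is a loopless multigraph with edge set $E$ whose $\delta$-subdivision $Y$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $Y$ has at most $2^{3f}$ points and maximum degree at most $2000f$.
\item If $p\colon E\to\mathbb R_{\ge0}$ is supported on at most $|E|/64$ edges, then a random wedge satisfies $\Ex\,(p(e)-p(e'))^+\ge\frac18\Ex\,p(e)$.
\item $Y$ is partitioned into totally ordered \emph{chains} of at least $2^{f-1}$ points each. Call a move to a lower point of the same chain a \emph{jump}. Every closed sequence of jumps and steps along edges of $Y$ that contains a jump has at least $f\delta/100$ steps.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a prime $q\in[2^f,2^{f+1}]$ and let $d=1000f$. Choose $g_i=(a_i,h_i)\in\Z_q^2$ for $i\in[d]$ independently and uniformly. With positive probability, both of the following hold:
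\begin{enumerate}[label=(\alph*)]
\item $\frac1d\sum_i\operatorname{Re}\chi(g_i)\le\frac1{16}$ for every nontrivial character $\chi$ of $\Z_q^2$;
\item $\sum_iz_ia_i\not\equiv0\pmod q$ for every nonzero $z\in\Z^d$ with $\|z\|_1\le f/100$.
\end{enumerate}
Indeed, (a) fails with probability at most $q^2e^{-d/512}=o(1)$ by Hoeffding's inequality. In (b) there are at most $\binom{2d+\lfloor f/100\rfloor}{\lfloor f/100\rfloor}\le2^{f/2}$ vectors, and each fails with probability $1/q$.

Represent $h_i$ by an integer with $|h_i|\le(q-1)/2$, so that $g_i\in\Z_q\times\Z$. The multigraph has node set $\Z_q\times\{0,\dots,q-1\}$. It has an edge $(v,i)$ between $v$ and $v+g_i$ whenever both are nodes. There are no loops, by (b). For every node $v$ and every $i$, at least one of $v\pm g_i$ is a node. So all degrees are between $d$ and $2d$, and $|E|\le dq^2$. This gives (i).

For (ii), by integrating over level sets it suffices to consider the indicator of a nonempty set $E'$ of at most $|E|/64$ edges. Let $U$ be the set of nodes at which more than half of the edges belong to $E'$. Then $|U|\le4|E'|/d\le q^2/16$. Our multigraph is a subgraph of the Cayley graph of $\Z_q^2$ with generators $g_i$. By (a), the number of edges inside $U$ is therefore at most
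\[
  d|U|\left(\frac{|U|}{q^2}+\frac1{16}\right)\le\frac{|E'|}2 .
\]
Given $e\in E'$, we thus have $v\notin U$ with probability at least $\frac14$, and $e'\notin E'$ with probability at least $\frac18$.

For (iii), number the points of the edge $(v,i)$ starting at $v$. A chain consists of the points $(((u,h),i),t)$ with fixed $u,i,t$, ordered by $h$. It has $q-|h_i|\ge2^{f-1}$ points. Let $\mathbf e_i$ be the $i$-th unit vector of $\mathbb R^d$. We give the point $((v,i),t)$
\begin{itemize}
\item the \emph{anchor} $v$ and the \emph{offset} $(t-\frac12)\mathbf e_i$ if $t\le\delta/2$, and
\item the anchor $v+g_i$ and the offset $(t-\frac12-\delta)\mathbf e_i$ otherwise.
\end{itemize}
Follow the closed sequence, and let $z_i$ count with sign how often it crosses the middle of an edge of type $i$. The vector $\delta z+\text{offset}$ changes by at most $1$ in $\ell_1$-norm in a step, and it does not change in a jump. So the sequence has at least $\delta\|z\|_1$ steps, where $z$ is the final vector. The steps move the anchor by $\sum_iz_ig_i$ in total. The jumps move it by $(0,-h)$ in total, for some $h>0$. As the sequence is closed, we get $z\ne0$ and $\sum_iz_ia_i\equiv0$. Now (b) gives $\|z\|_1>f/100$.
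\end{proof}

For $B\in\cB_j$ let $Y_B$ be the gadget with $f=f_j$ and $\delta=r_j/4$, and let $X=\prod_BY_B$. For every $x\in X$,
\begin{equation}\label{eq:sizes}
  \log|X|\le3kf_1T,\qquad |N(x)|\le(2000f_k+1)^{8kT}\le2^{T^2/2}.
\end{equation}
A \emph{level} is a pair $(\ell,J)$ of a time $\ell$ and a set $J\subseteq[k]$ of size $k/2$. An online labeling of $X$ is \emph{separating} if the following holds for every level $(\ell,J)$: whenever $x'$ arises from $x$ by one jump in each block $B_j(\ell)$ with $j\in J$, we have $c_\ell(x')\ne c_\ell(x)$.

\subsection{The Hard Graph}
Number the levels $1,\dots,M$ in nondecreasing order of time, and note that $M\le T2^k\le T^2$. Let $R=2^{T^2}$. A \emph{state} is a pair $(x,F)\in X\times[R]^M$; we think of $F_\lambda$ as the fuel of level $\lambda$. The graph $G$ has four nodes for each state, marked top, bot, in and out. Its edges are as follows.
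\begin{itemize}
\item \emph{Gates:} $(z,F)^{\rm in}\to(z,F)^{\rm out}$.
\item \emph{Connectors:} $(x,F)^{\rm top}\to(x,F)^{\rm bot}$, as well as $(x,F)^{\rm top}\to(z,F)^{\rm in}$ and $(z,F)^{\rm out}\to(x,F)^{\rm bot}$ for all $x\in N(z)$.
\item \emph{Edges of level $\lambda=(\ell,J)$:} $(x,F)^{\rm bot}\to(x',F')^{\rm top}$ whenever $F'_{<\lambda}=F_{<\lambda}$ and one of the following holds.
\begin{itemize}
\item \emph{Burn:} $F'_\lambda<F_\lambda$, and $x'$ agrees with $x$ on all blocks revealed at time $\ell$.
\item \emph{Refill:} $x'$ differs from $x$ by a jump in each block $B_j(\ell)$ with $j\in J$, and agrees with $x$ on all other blocks revealed at time $\ell$.
\end{itemize}
\end{itemize}
Coordinates that are not mentioned in a burn or refill may change arbitrarily. By~\eqref{eq:sizes}, the number of nodes is
\begin{equation}\label{eq:n0}
  n_0=4|X|R^M\le2^{4kf_1T}.
\end{equation}

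\begin{lemma}[Girth]\label{lem:girth}
Every directed cycle of $G$ contains at least $g:=f_1b^k/6400$ gates.
\end{lemma}
\begin{proof}
Gates and connectors alone form no cycle. Let $\lambda=(\ell,J)$ be the smallest level of an edge on the cycle. Only its edges of level $\lambda$ can change $F_\lambda$, and burns decrease it. So the cycle contains a refill of level $\lambda$.

For $j\in J$, the block $B_j(\ell)$ is revealed at the time of every level $\lambda'\ge\lambda$. Hence its coordinate changes only by jumps and by passing through gates, and it makes at least one jump. By Lemma~\ref{lem:gadget}(iii), the gates move this coordinate by a total distance of at least $f_jr_j/400=f_1b^k/400$. Passing through one gate moves $x$ by distance at most $8k$. All blocks $B_j(\ell)$ contain $\ell$, so their movements in one gate sum to at most $8k$. The number of gates is thus at least $\frac k2\cdot\frac{f_1b^k}{400}\cdot\frac1{8k}=g$.
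\end{proof}

\begin{lemma}[Extracting a Labeling]\label{lem:extract}
Suppose that $G$ becomes acyclic after deleting a $\rho$-fraction of its gates. Then $X$ has a separating online labeling of cost at most $2\rho+1/b$.
\end{lemma}
\begin{proof}
Identify the nodes with their positions $1,\dots,n_0$ in a topological order of the remaining graph. Choose $F,F'\in[R]^M$ and a ranking of $[n_0]$, all uniformly and independently.

\paragraph{The Labeling.}
For a level $\lambda=(\ell,J)$, a point $x\in X$ and a value $a\in[R]$, consider the states that agree with $x$ on the blocks revealed at time $\ell$ and whose fuel vector starts with $(F_{<\lambda},a)$. Let $I_\lambda(x,a)\subseteq[n_0]$ be the smallest interval that contains the top and bottom nodes of all these states. Each top node precedes its bottom node. So the burn edges force the intervals $I_\lambda(x,R),\dots,I_\lambda(x,1)$ to be disjoint and to appear in this order.

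Let $K_\lambda(x)$ be the smallest interval that contains the two \emph{end intervals} $I_\lambda(x,F_\lambda)$ and $I_\lambda(x,F'_\lambda)$. Let $\pi_\lambda(x)$ be the element of $K_\lambda(x)$ of smallest rank. We define $c_\ell(x)$ as the tuple of the values $\pi_\lambda(x)$ over all levels of time at most $\ell$. This is an online labeling.

If $x'$ arises from $x$ by the jumps of level $\lambda$, then the refill edges place every $I_\lambda(x,a)$ before every $I_\lambda(x',a')$. So $K_\lambda(x)$ and $K_\lambda(x')$ are disjoint, and the labeling is separating. It remains to bound its expected cost. Let $z\in X$ be uniform.

\paragraph{Blocked Prefixes.}
Call a fuel prefix of length $\lambda$ \emph{blocked} if we deleted the gates of all states that extend this prefix and agree with $z$ on the blocks revealed at the time of $\lambda$. Let $q_\lambda$ be the probability that $F_{\le\lambda}$ is the shortest blocked prefix of $F$. If $F$ has a blocked prefix, then the gate of $(z,F)$ is deleted. Thus $\sum_\lambda q_\lambda\le\rho$.

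Suppose that $F_{\le\lambda}$ or $(F_{<\lambda},F'_\lambda)$ is blocked for some $\lambda$, and take the smallest such $\lambda$. Then one of these two vectors is blocked while none of its proper prefixes is. Both vectors are uniformly distributed. So this event has probability at most $2\sum_\lambda q_\lambda\le2\rho$.

\paragraph{Hitting an End Interval.}
Fix $\lambda$, $x$, $F_{<\lambda}$ and $F'_\lambda$. Let $m_a$ be the size of $K_\lambda(x)$ when $F_\lambda=a$. For $a>F'_\lambda$ we have
\[
  \frac{|I_\lambda(x,a)|}{m_a}\le1-\frac{m_{a-1}}{m_a}\le\ln\frac{m_a}{m_{a-1}},
\]
and a symmetric bound holds for $a<F'_\lambda$. Summing over $a$ shows that $\pi_\lambda(x)\in I_\lambda(x,F_\lambda)$ has probability at most $(1+2\ln n_0)/R$. The same holds for the other end interval. By~\eqref{eq:sizes} and~\eqref{eq:n0}, the probability that $\pi_\lambda(x)$ lies in an end interval for some $\lambda$ and some $x\in N(z)$ is at most $M2^{T^2/2}\cdot2(1+2\ln n_0)/R\le1/b$.

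\paragraph{The Remaining Case.}
Suppose that neither event occurs, and fix $\lambda$. Since $F_{\le\lambda}$ is not blocked, there is a surviving gate that witnesses this, say at the state $(z',F'')$. Given $x\in N(z)$, let $x'$ agree with $x$ on the revealed blocks and with $z'$ elsewhere. Then $x'\in N(z')$, so the gate lies between the top and bottom nodes of $(x',F'')$. Thus the intervals $I_\lambda(x,F_\lambda)$ for $x\in N(z)$ have a common element. Likewise, so do the intervals $I_\lambda(x,F'_\lambda)$.

Let $K$ be the interval spanned by these two elements. For every $x\in N(z)$ we have $K\subseteq K_\lambda(x)$, and $K_\lambda(x)\setminus K$ is covered by the end intervals. Hence $\pi_\lambda(x)$ is the element of $K$ of smallest rank, which does not depend on $x$. So $c_T$ is constant on $N(z)$.

The expected cost is therefore at most $2\rho+1/b$, and some outcome achieves this bound.
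\end{proof}

\subsection{Reduction to the Torus}

\begin{lemma}[Separation Forces Bias]\label{lem:torus}
Let $c$ be a separating online labeling of $X$. There is a random online labeling $c'$ of $Q$ with $\Ex\cost(c')\le\cost(c)$ and $\Ex\bias(c')\ge\frac1{20}$.
\end{lemma}
\begin{proof}
For every block $B\in\cB_j$, independently choose a random wedge $(e,v,e')$ in its multigraph. Starting at $v$, list the $r_j/4$ points of $e$, then list them again in reverse order, and then do the same for $e'$. This defines a map $\gamma_B\colon\Z_{r_j}\to Y_B$ that sends neighbors to equal or adjacent points. The product map $\gamma\colon Q\to X$ does not increase distances. If $z\in Q$ is uniform, then $\gamma(z)$ is uniform in $X$. So $c'=c\circ\gamma$ is an online labeling with $\Ex\cost(c')\le\cost(c)$.

\paragraph{Many Blocks Are Thin.}
The \emph{$B$-fiber} of $x\in X$ is the set of points that agree with $x$ outside the coordinate $B$. Call $B\in\cB_j$ \emph{thin at $x$} if at most a $2^{-f_j/2}$-fraction of this fiber has the same label $c_B$ as $x$.

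Fix a level $(\ell,J)$ with $J=\{j_1,\dots,j_{k/2}\}$. Let $X_0=X$. Let $X_i$ consist of those $x\in X_{i-1}$ from which a jump in $B_{j_i}(\ell)$ leads to a point of $X_{i-1}$ with the same label $c_\ell$. Starting from a point of $X_{k/2}$, we could jump once in each of the $k/2$ blocks without changing the label. Since $c$ is separating, $X_{k/2}$ is empty.

Now let $j=j_i$ and $B=B_j(\ell)$. On each chain of a $B$-fiber, the set $X_{i-1}\setminus X_i$ has at most one point with any given label $c_\ell$. The points of the fiber at which $B$ is not thin carry at most $2^{f_j/2}$ labels $c_B$, and hence at most that many labels $c_\ell$. So the points of $X_{i-1}\setminus X_i$ at which $B$ is not thin form at most a $2^{1-f_j/2}$-fraction of $X$.

We take a union bound over $J$ and $i$. For all but a fraction $k2^{k+1-f_1/2}\le0.01$ of the points $x$, every $J$ contains some $j$ for which $B_j(\ell)$ is thin at $x$. At such a point, more than half of the blocks containing $\ell$ are thin. Averaging over $\ell$, we get for uniform $j\in[k]$, $B\in\cB_j$ and $x\in X$ that
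\begin{equation}\label{eq:thin}
  \Pr(B\text{ is thin at }x)\ge0.49 .
\end{equation}

\paragraph{Thin Blocks Have Bias.}
Fix a block $B$, the wedges of all other blocks, and a context $\xi$ for $B$. The label $c_B$ is now a function of a point $y\in Y_B$ and of the torus coordinates of the blocks $A\subsetneq B$. Let $E$ be the edge set of the multigraph of $B$. For $e\in E$, let $p_\alpha(e)$ be the probability of the label $\alpha$ when $y$ is uniform on $e$ and these coordinates are uniform.

Call $\alpha$ \emph{rare} if $p_\alpha$ is supported on at most $|E|/64$ edges. At most $|Q|$ labels occur on each edge, so at most $64|Q|$ labels are not rare. For uniform $y\in Y_B$, the probability that $B$ is thin and the label is not rare is therefore at most $64|Q|2^{-f_1/2}\le0.01$. By Lemma~\ref{lem:gadget}(ii), the expectation over the wedge of $B$ satisfies
\[
  \Ex\bias(B,\xi)=\sum_\alpha\Ex\,\bigl(p_\alpha(e)-p_\alpha(e')\bigr)^+
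  \ge\frac{\Pr(\text{the label is rare})}8\ge\frac{\Pr(B\text{ is thin})-0.01}8 .
\]
Averaging over everything that we fixed and using~\eqref{eq:thin} gives $\Ex\bias(c')\ge0.06$.
\end{proof}

\section{A Direct-Sum Lemma for Online Labelings}\label{sec:sum}
In this section we prove the following lemma and then deduce both theorems.

\begin{lemma}[Direct Sum]\label{lem:sum}
Every online labeling $c$ of $Q$ satisfies
\[
  b\cdot\cost(c)\ge\frac{k^2}7\cdot\bias(c)-22k .
\]
\end{lemma}

For comparison, cutting all cycles of one scale into halves costs $\Theta(k/b)$, where the factor $k$ comes from the radius of $N(z)$. The lemma says that constant bias costs $\Omega(k)$ times as much.

\subsection{Needles}
Fix an online labeling $c$ of $Q$, a block $B\in\cB_j$ and a context $\xi$. Let $Q_B$ be the product of the cycles of the blocks $A\subseteq B$, and view $c_B$ as a function on $Q_B$. A point of $Q_B$ is \emph{good} if $c_B$ is constant on its ball of radius $4k$ in $Q_B$. All other points are \emph{bad}, and they form the set $\Bad(B,\xi)$.

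A \emph{segment} with \emph{direction} $A\subseteq B$ is a sequence of distinct points $z,z+\mathbf e_A,\dots,z+i\mathbf e_A$ of $Q_B$. A family of segments is \emph{conflict-free} if, whenever two of its members share a point, their directions are disjoint blocks.

\begin{lemma}[Packing]\label{lem:packing}
Consider a conflict-free family of segments. Suppose that each segment contains a good point, and also a point $z$ with $c_B(z)\ne c_B(z+\mathbf e_A)$, where $A$ is its direction. Then the family has at most $|\Bad(B,\xi)|/k$ members.
\end{lemma}
\begin{proof}
Embed $Q_B$ in the real torus with the same side lengths. The norm $\|v\|=\max_\ell\sum_{A\ni\ell}|v_A|$ extends $\dist$ to this torus. The torus is tiled by the unit cubes with lowest corners $z\in Q_B$, and the cube of $z$ lies within distance $k$ of $z$. Let $\theta(x)$ be the distance from $x$ to the set of good points, and let
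\[
  u(x)=\min\{1,\max\{0,\,2-\theta(x)/k\}\}.
\]
This function is $\frac1k$-Lipschitz and equals $1$ on the cube of every good point. If $c_B(z)\ne c_B(z+\mathbf e_A)$, then $\theta(z)\ge4k$, so $u=0$ on the cube of $z$. Hence, for each segment in the family, the integral of $|\partial_Au|$ over the cubes of its points is at least $1$.

By Rademacher's theorem, $u$ is differentiable almost everywhere. For pairwise disjoint blocks $A$, every vector $\sum_A\pm\mathbf e_A$ has norm at most $1$, so $\sum_A|\partial_Au|\le1/k$ almost everywhere. Summing the integrals over the family, each bad cube contributes at most $1/k$ and each good cube contributes nothing.
\end{proof}

\begin{definition}[Needle System]
A \emph{needle} for $(B,\xi)$ is a segment $I$ with two subsets $W^-,W^+\subseteq I$, its \emph{windows}. Each window consists of $r_j/k^{16}$ good points with a common label $c_B$, and the labels of the two windows differ. A \emph{system} is a family of needles whose segments are conflict-free and whose windows are pairwise disjoint. Its \emph{mass} is the number of needles times $r_j/|Q_B|$.
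\end{definition}

\subsection{Growth Lemma}
We construct a system for every block and every context, in increasing order of scale. The next lemma is the inductive step.

\begin{lemma}[Growth]\label{lem:growth}
Let $B\in\cB_j$, and let $\xi$ be a context with $|\Bad(B,\xi)|\le k^4|Q_B|/r_j$. Suppose that each child of $B$ has a system of mass at most $j-1$ in each context extending $\xi$. Let $\bar\mu$ be the average of these masses, with $\bar\mu=0$ if $j=1$. Then $(B,\xi)$ has a system whose mass is at most $j$ and at least
\[
  \bar\mu+\frac{\bias(B,\xi)}7-\frac{20}k .
\]
\end{lemma}
\begin{proof}
Write $r=r_j$. We use the integers
\[
  w=k^4r,\qquad h=r/k^6,\qquad s=r/k^{11},\qquad w'=r/k^{16}.
\]
The windows of the children have size $w$, and the new windows must have size $w'$.

Let $C_1,\dots,C_b$ be the children in order of time. Then $Q_B=\Z_r\times\Omega$, where $\Omega=Q_{C_1}\times\dots\times Q_{C_b}$. (For $j=1$, $\Omega$ is a single point and there are no needles to inherit.) We write points as $(t,x)$ with $x=(x_1,\dots,x_b)$, and we call $t$ the \emph{row}. Let $\omega=|\Omega|$. There are at most $k^4\omega$ bad points, and a system of mass $\mu$ has $\mu\omega$ needles. A context for $C_i$ extending $\xi$ is given by $(t,x_{<i})$. Unless stated otherwise, ``label'' refers to $c_B$.

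\paragraph{Step 1: Copying the Needles of the Children.}
Partition the rows into \emph{strips} of $h$ consecutive rows. By averaging over the rotations of this partition, we can ensure that the rows within distance $s$ of the first row of some strip contain at most
\begin{equation}\label{eq:border}
  \frac{2s+1}h\cdot k^4\omega\le\frac{3\omega}k
\end{equation}
bad points in total.

Each row $t$ inherits a family of needles in $\Omega$ as follows. For every $i$ and $x_{<i}$, take the system of $C_i$ in the context $(t,x_{<i})$, and place one copy of it at every value of $x_{>i}$. We call the copies of one needle \emph{twins}. Since $r_{j-1}=br$, each row inherits at most $k\omega/r$ needles, and all rows together inherit $\bar\mu\omega$. The segments in one row are conflict-free, because different children are disjoint blocks.

In each strip, choose as the \emph{base row} a row that inherits the most needles. Let $\cE=\cE_1\cup\dots\cup\cE_b$ be its family, split by child. We write $I_e,W_e^-,W_e^+\subseteq\Omega$ for the segment and windows of $e\in\cE$. A \emph{pair} $(e,t)$ consists of a row $t$ and a needle $e$ from the family $\cE$ of its strip. The number of pairs is between $\bar\mu\omega$ and $k\omega$.

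\begin{claim}[Cancellation]\label{clm:mart}
The following hold for each strip.
\begin{enumerate}[label=(\alph*)]
\item If the coefficients $\varepsilon_e\in[-1,1]$ are equal on twins, then
\[
  \sum_{x\in\Omega}\Bigl|\sum_{e\in\cE}\frac{\varepsilon_e}w\bigl(1_{W_e^+}(x)-1_{W_e^-}(x)\bigr)\Bigr|\le\frac{\omega}{kr}.
\]
\item Every set $Z\subseteq\Omega$ satisfies
\[
  \sum_{e\in\cE}\frac{|Z\cap(W_e^-\cup W_e^+)|}w\le\frac{2k|Z|}r+\frac\omega{kr}.
\]
\end{enumerate}
\end{claim}
\begin{proof}
For (a), let $\psi_i(x)$ be the part of the inner sum that comes from $\cE_i$. It depends only on $x_{\le i}$, and it sums to zero over $x_i$. So the functions $\psi_i$ are pairwise orthogonal. The windows in $\cE_i$ are disjoint, and thus $\sum_x\psi_i(x)^2\le2|\cE_i|/w$. By Cauchy--Schwarz,
\[
  \sum_x\Bigl|\sum_i\psi_i(x)\Bigr|\le\sqrt{\frac{2\omega|\cE|}w}\le\frac\omega r\sqrt{\frac2{k^3}}\le\frac\omega{kr}.
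\]
For (b), let $\eta_i=\frac1w\sum_{e\in\cE_i}(1_{W_e^+}+1_{W_e^-})$, and let $\bar\eta_i$ be its average over $x_i$. The mass bound for the children gives $\bar\eta_i\le2k/(br)$ everywhere. The functions $\eta_i-\bar\eta_i$ have all the properties of the $\psi_i$ that we just used. Summing $\sum_i\eta_i\le2k/r+|\sum_i(\eta_i-\bar\eta_i)|$ over $Z$ proves (b).
\end{proof}

\paragraph{Step 2: Splitting.}
For a pair $(e,t)$, a \emph{run} is a maximal subsegment of $\{t\}\times I_e$ with constant label. We first count the runs that contain a good point. At most $k\omega$ of them are the last run of their pair. The others satisfy the assumptions of Lemma~\ref{lem:packing}, so there are at most $k^3\omega$ of them. In total there are at most $k^4\omega$.

We process these runs in any order. If the current run has at least $2w'$ good points that are not yet reserved, it reserves $2w'$ of them and is called \emph{served}. Otherwise it reserves all of its unreserved good points. Let $U_t\subseteq\Omega$ be the set of points in row $t$ that are bad or reserved at the end. Then
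\begin{equation}\label{eq:U}
  \sum_t|U_t|\le3w'k^4\omega ,
\end{equation}
and for every pair $(e,t)$, each point of $I_e\setminus U_t$ lies in a served run of this pair.

Consider two served runs of the same pair that have different labels and no served run between them. They yield a \emph{horizontal needle}. Its windows are the last $w'$ points reserved by the first run and the first $w'$ points reserved by the second run. Its segment is the shortest subsegment that contains both windows. The horizontal needles of one pair have disjoint segments, so all horizontal needles together form a system. Let $m(e,t)$ be the number obtained from $(e,t)$, and put
\[
  \hgain=\sum_{(e,t)}(m(e,t)-1)^+ .
\]

We next show that few pairs yield no needle. Let $Z_t$ consist of $U_t$ and of all $x$ such that $(t',x)$ is bad for some row $t'$ in the strip of $t$. If $x\notin Z_t$, then $x$ has the same label in all rows of that strip. By~\eqref{eq:U}, we have $\sum_t|Z_t|\le(3w'+h)k^4\omega\le2hk^4\omega$. Define the \emph{defect} of a pair as $d(e,t)=|Z_t\cap(W_e^-\cup W_e^+)|/w$. Claim~\ref{clm:mart}(b) gives
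\begin{equation}\label{eq:defect}
  \sum_{(e,t)}d(e,t)\le\frac{4hk^5\omega}r+\frac\omega k=\frac{5\omega}k .
\end{equation}
If $d(e,t)<1$, then each window of $e$ has a point outside $Z_t$. These two points have different labels in the base row, because $c_B$ refines the labeling of the child. So they also have different labels in row $t$, where they lie in served runs. Hence $m(e,t)\ge1$. It follows that the number of horizontal needles is at least
\begin{equation}\label{eq:horizontal}
  \bar\mu\omega+\hgain-5\omega/k .
\end{equation}

\paragraph{Step 3: Exchanging.}
Choose a uniformly random residue modulo $s$, and call the rows with this residue \emph{grid rows}. Steps 1 and 2 do not depend on this choice, and all expectations below are over it. A grid row $t$ is \emph{internal} if the rows $t,\dots,t+s$ lie in one strip.

A \emph{column} $(t,x)$, for a grid row $t$, is the segment $\{t,\dots,t+s-1\}\times\{x\}$ with direction $B$. It is \emph{cut} if $c_B(t,x)\ne c_B(t+s,x)$. A cut column is \emph{exceptional} if
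\begin{enumerate}[label=(\roman*)]
\item $t$ is not internal, or
\item one of its first $w'$ or last $w'$ points is bad, or
\item $x\in U_t\cup U_{t+s}$.
\end{enumerate}
Let $\exc$ be the number of exceptional columns. The columns are disjoint, and every cut column contains a bad point. Using~\eqref{eq:border} for (i) and~\eqref{eq:U} for (iii), we obtain
\begin{equation}\label{eq:exc}
  \Ex\,\exc\le\frac{3\omega}k+\frac{2w'}s\cdot k^4\omega+\frac2s\cdot3w'k^4\omega=\frac{11\omega}k .
\end{equation}

Every other cut column is a needle, with its first $w'$ and last $w'$ points as windows. Indeed, these points are good, so their labels are $c_B(t,x)$ and $c_B(t+s,x)$, respectively. We call these needles \emph{vertical}.

Form the bipartite graph that joins a horizontal and a vertical needle if their segments intersect. Let $\nu$ be the size of a maximum matching, and let $\vgain\ge0$ be the number of vertical needles minus $\nu$. An independent set in this graph is a system. By K\H{o}nig's theorem, there is an independent set that misses only $\nu$ needles. By~\eqref{eq:horizontal}, its size is at least
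\begin{equation}\label{eq:size}
  \bar\mu\omega+\hgain+\vgain-5\omega/k .
\end{equation}
It remains to bound the bias in terms of $\hgain$ and $\vgain$.

\paragraph{Step 4: Assigning Columns to Needles.}
Define the \emph{penalty} of a pair as $\pen(e,t)=(m(e,t)-1)^++2d(e,t)$. For an internal grid row $t$, call a needle $e\in\cE$ of its strip \emph{regular at $t$} if $\pen(e,t)+\pen(e,t+s)<1$. Put
\[
  \irr=s\sum_{t\text{ internal}}\ \sum_{e\in\cE}\bigl(\pen(e,t)+\pen(e,t+s)\bigr).
\]
Each row is a grid row with probability $1/s$, so~\eqref{eq:defect} gives
\begin{equation}\label{eq:irr}
  \Ex\,\irr\le2\,\hgain+20\omega/k .
\end{equation}

For $e\in\cE_i$, let $\beta_e^-\ne\beta_e^+$ be the values of $c_{C_i}$ on its two windows in the base row.

\begin{claim}[Regular Needles]\label{clm:regular}
Let $e\in\cE_i$ be regular at $t$. There are labels $\alpha^-,\alpha^+$ that refine $\beta_e^-,\beta_e^+$, respectively, such that for both $t'\in\{t,t+s\}$:
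\begin{itemize}
\item $c_B(t',x)\in\{\alpha^-,\alpha^+\}$ for all $x\in I_e\setminus U_{t'}$, and
\item $c_B(t',x)=\alpha^\pm$ for all $x\in W_e^\pm\setminus Z_{t'}$.
\end{itemize}
\end{claim}
\begin{proof}
The two defects sum to less than $\frac12$. So each window $W_e^\pm$ has a point outside $Z_t\cup Z_{t+s}$. This point has the same label $\alpha^\pm$ in all rows of the strip, including the base row. Hence $\alpha^\pm$ refines $\beta_e^\pm$. Since $m(e,t')\le1$, the served runs of $(e,t')$ carry at most two labels, and these must be $\alpha^-$ and $\alpha^+$. This proves the first statement. A point of $W_e^\pm\setminus Z_{t'}$ has the same label in row $t'$ as in the base row. So its label refines $\beta_e^\pm$, and the second statement follows from the first.
\end{proof}

We say that a column $(t,x)$ with internal $t$ \emph{fits} a needle $e\in\cE_i$ of its strip if
\[
  x\in I_e\qquad\text{and}\qquad\{c_{C_i}(t,x),\,c_{C_i}(t+s,x)\}=\{\beta_e^-,\beta_e^+\}.
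\]
Such a column is cut. An \emph{assignment} maps some columns to needles that they fit, so that each needle receives at most $s$ columns from each grid row.

\begin{claim}[Online Assignment]\label{clm:assign}
There is an assignment of at least $\nu-\hgain-\irr$ columns that treats twins alike. That is, if $(t,x)$ is assigned to $e\in\cE_i$, then changing $x_{>i}$ gives a column that is assigned to the corresponding twin of $e$.
\end{claim}
\begin{proof}
Start with the matching from Step 3. For each pair, keep at most one matching edge that uses a horizontal needle of this pair. This discards at most $\hgain$ edges. A remaining edge joins a column $(t,x)$ to a needle from a pair $(e,t')$ with $t\le t'<t+s$ and $x\in I_e$; we map this column to $e$. Then $e$ receives at most $s$ columns from row $t$. Discard them if $e$ is not regular at $t$, which removes at most $\irr$ columns in total. Each remaining column is cut and not exceptional, so it fits its needle by Claim~\ref{clm:regular}. Thus some assignment has the required size.

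It now suffices to find a \emph{maximum} assignment that treats twins alike. Suppose that $(t,x)$ fits $e\in\cE_i$. For $i'<i$, the function $c_{C_{i'}}$ is constant along $I_e$ in the base row. So $\beta_e^-$ and $\beta_e^+$ refine the same value of $c_{C_{i'}}$. Hence $i$ is the first index for which $c_{C_i}(t,x)\ne c_{C_i}(t+s,x)$. In particular, a column fits needles of at most one child.

The assignment problem therefore splits into independent problems, one for each $t$, $i$ and $x_{>i}$. Since $c_{C_i}$ does not depend on $x_{>i}$, the problems with the same $t$ and $i$ are identical. We use the same maximum solution for all of them.
\end{proof}

\paragraph{Step 5: Bounding the Bias.}
Recall the distributions $P_t$ from Section~\ref{sec:prelims}, and let
\[
  \Phi=\omega\sum_{t\text{ grid row}}\TV(P_t,P_{t+s}).
\]
By convexity, $\bias(B,\xi)$ is at most the average of $\TV(P_t,P_{t+r/2})$ over $0\le t<r/2$. Since $s$ divides $r/2$, the triangle inequality gives
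\begin{equation}\label{eq:bias}
  \omega\cdot\bias(B,\xi)\le\Ex\,\Phi .
\end{equation}
For each grid row $t$, choose a $\{0,1\}$-valued function $\varphi_t$ on the labels that attains the total variation distance. Then
\[
  \Phi=\sum_{\text{cut columns }(t,x)}\bigl(\varphi_t(c_B(t,x))-\varphi_t(c_B(t+s,x))\bigr).
\]
Fix the assignment from Claim~\ref{clm:assign}. There are $\nu+\vgain+\exc$ cut columns. So the unassigned ones contribute at most $\vgain+\exc+\hgain+\irr$ to $\Phi$.

Let $(t,x)$ be assigned to $e\in\cE_i$. Give it the sign $\sigma=+1$ if $c_{C_i}(t,x)=\beta_e^+$, and $\sigma=-1$ otherwise. We replace its term in $\Phi$ by
\begin{equation}\label{eq:smooth}
  \frac\sigma w\sum_{y\in\Omega}\varphi_t(c_B(t,y))\bigl(1_{W_e^+}(y)-1_{W_e^-}(y)\bigr).
\end{equation}
Suppose that the column is not exceptional and that $e$ is regular at $t$. By Claim~\ref{clm:regular}, the original term equals $\sigma\cdot(\varphi_t(\alpha^+)-\varphi_t(\alpha^-))$, and it differs from~\eqref{eq:smooth} by at most $d(e,t)$. In all other cases the two differ by at most $2$. Each needle receives at most $s$ columns from each grid row, so the replacements change the sum by at most $2\,\exc+2\,\irr$.

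For a fixed grid row $t$, let $\varepsilon_e$ be $1/s$ times the sum of the signs of the columns assigned to $e$. These coefficients lie in $[-1,1]$. They are equal on twins, since neither the assignment to $\cE_i$ nor the signs depend on $x_{>i}$. By Claim~\ref{clm:mart}(a), the terms~\eqref{eq:smooth} of row $t$ sum to at most $s\omega/(kr)$. There are $r/s$ grid rows, and therefore
\[
  \Phi\le\vgain+\hgain+3\,\irr+3\,\exc+\omega/k .
\]
Taking expectations and using \eqref{eq:exc}, \eqref{eq:irr} and~\eqref{eq:bias}, we get
\[
  \omega\cdot\bias(B,\xi)\le\Ex\,\vgain+7\,\hgain+94\omega/k .
\]
So for some choice of the grid, $\hgain+\vgain\ge\omega\cdot\bias(B,\xi)/7-14\omega/k$. By~\eqref{eq:size}, the resulting system has at least the required mass. If it has more than $j\omega$ needles, we keep exactly $j\omega$ of them. This is enough, because $\bar\mu\le j-1$ and $\bias(B,\xi)\le1$.
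\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sum}]
Let $p=\cost(c)$. We may assume that $bp\le k^2$, since otherwise the claim is trivial. Call a context \emph{heavy} if it violates the bound on $|\Bad(B,\xi)|$ in Lemma~\ref{lem:growth}. We first show that heavy contexts are rare.

Let $\Gamma_\ell$ be the set of $z\in Q$ for which $c_\ell$ is not constant on $N(z)$, and let $\Gamma_0=\emptyset$. These sets increase with $\ell$, and membership in $\Gamma_\ell$ depends only on the blocks revealed at time $\ell$. Let $p_B$ be the density of $\Gamma_{\max B}\setminus\Gamma_{\min B-1}$. Then $\sum_{B\in\cB_j}p_B=p$ for each $j$.

A context for $B\in\cB_j$ determines membership in $\Gamma_{\min B-1}$, and at most a $p$-fraction of the contexts belong to this set. In every other context, all bad points lie in $\Gamma_{\max B}\setminus\Gamma_{\min B-1}$. By Markov's inequality, the fraction of heavy contexts is at most $p+p_Br_j/k^4$. Since $r_j=b|\cB_j|$, the average of this bound over $B\in\cB_j$ is $p+bp/k^4\le2/k^2$.

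Now construct systems in increasing order of scale. We use the empty system in heavy contexts and Lemma~\ref{lem:growth} in all others. In a heavy context we miss the bound of that lemma by at most $k$. Let $\mu_j$ be the average mass over all blocks of scale $j$ and their contexts, and let $\mu_0=0$. Then
\[
  \mu_j\ge\mu_{j-1}+\frac{\bias_j(c)}7-\frac{20}k-k\cdot\frac2{k^2}.
\]
Summing over $j$ gives $\mu_k\ge k\cdot\bias(c)/7-22$. The only block of scale $k$ is $[T]$. Its context is empty and it has $p|Q|$ bad points. So Lemma~\ref{lem:packing} gives $\mu_k\le r_kp/k=bp/k$, and the claim follows.
\end{proof}

\subsection{Proofs of the Main Theorems}
Given a sufficiently large $n$, let $k$ be the largest even integer with $12kT^5\le\log n$, where $T=k^{20(k-1)}$ as before. Let $f_1=\lfloor(\log n)/(12kT)\rfloor$. Replacing $k$ by $k+2$ at most squares $T$, so $T^4\le f_1\le\log n\le T^{11}$. Thus $f_1$ is in the required range. Moreover $\log\log n=\Theta(k\log k)$, which means that $k=\Theta(\log\log n/\log\log\log n)$. By~\eqref{eq:n0}, the graph $G$ has $n_0\le n^{1/3}$ nodes.

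Suppose that deleting a $\rho$-fraction of the gates makes $G$ acyclic. We apply Lemmas~\ref{lem:extract} and~\ref{lem:torus} and take expectations in Lemma~\ref{lem:sum}. This gives $2\rho b+1\ge k^2/140-22k$. For large $k$ we conclude that
\begin{equation}\label{eq:rho}
  \rho\ge\rho_0:=\frac{k^2}{300b}.
\end{equation}
With $g$ as in Lemma~\ref{lem:girth}, we have
\begin{equation}\label{eq:product}
  \rho_0g=\Omega(k^2f_1T)=\Omega(k\log n)=\Omega(\Lambda(n)).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ldd}]
Replace each gate of $G$ by a path of $n_0^2$ edges, and give all edges unit length. The new graph has at most $n_0^3\le n$ nodes, and all its cycles have length at least $n_0^2g$. Let $D=n_0^2g/3$. No two distinct nodes are within distance $D$ of each other in both directions. Hence every cut set $S$ of an LDD leaves an acyclic graph.

Let $\rho(S)$ be the fraction of gates whose path meets $S$. Let $o(S)$ be the number of edges in $S$ outside these paths. By~\eqref{eq:rho}, we always have $\rho(S)\ge\rho_0$ or $o(S)\ge1\ge\rho_0$. Each path has $n_0^2$ edges, and there are at most $n_0^2$ other edges. So if the LDD has loss $L$, then
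\[
  \rho_0\le\Ex\,\rho(S)+\Ex\,o(S)\le\frac{2n_0^2L}D=\frac{6L}g .
\]
By~\eqref{eq:product}, $L=\Omega(\Lambda(n))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fvs}]
The nodes of $H$ are the $n_1=n_0/4$ gates of $G$. There is an edge from one gate to another if $G$ has a gate-free path from the head of the first to the tail of the second.

By Lemma~\ref{lem:girth}, every cycle of $H$ has at least $g$ nodes. Giving each node weight $1/g$ shows that $\tau^*(H)\le n_1/g$. Conversely, the gates on a cycle of $G$ form a cycle of $H$. So deleting a set of gates that meets all cycles of $H$ makes $G$ acyclic, and~\eqref{eq:rho} gives $\tau(H)\ge\rho_0n_1$. By~\eqref{eq:product}, the ratio is at least $\rho_0g=\Omega(\Lambda(n))$.

Finally, $\tau(H)\ge\rho_0n_1\to\infty$, so Seymour's upper bound implies that $\tau^*(H)\to\infty$. Since $\tau^*(H)\le n$ and $\Lambda$ is eventually increasing, we obtain $\tau=\Omega(\tau^*\Lambda(\tau^*))$.
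\end{proof}

We have not tried to optimize the constants. The factor $\log\log\log n$ is lost because consecutive scales differ by a factor $b=k^{O(1)}$, which we use to control the error terms in Lemma~\ref{lem:growth}. We do not know whether a constant ratio suffices.

\begin{thebibliography}{HHWZ25}
\small
\bibitem[AF26]{AF26} S.~An and A.~Filtser. Directed low diameter decomposition for structured digraphs. arXiv:2606.31560, 2026.
\bibitem[AR94]{AR94} N.~Alon and Y.~Roichman. Random Cayley graphs and expanders. \emph{Random Structures \& Algorithms} 5, 1994.
\bibitem[Awe85]{Awe85} B.~Awerbuch. Complexity of network synchronization. \emph{Journal of the ACM} 32, 1985.
\bibitem[Bar96]{Bar96} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. \emph{FOCS}, 1996.
\bibitem[BFHL25]{BFHL25} K.~Bringmann, N.~Fischer, B.~Haeupler and R.~Latypov. Near-optimal directed low-diameter decompositions. \emph{ICALP}, 2025. arXiv:2502.05687.
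\bibitem[BGW20]{BGW20} A.~Bernstein, M.~Probst Gutenberg and C.~Wulff-Nilsen. Near-optimal decremental SSSP in dense weighted digraphs. \emph{FOCS}, 2020.
\bibitem[BNW22]{BNW22} A.~Bernstein, D.~Nanongkai and C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. \emph{FOCS}, 2022.
\bibitem[Bro97]{Bro97} A.~Z.~Broder. On the resemblance and containment of documents. \emph{Compression and Complexity of Sequences}, 1997.
\bibitem[CKN11]{CKN11} J.~Cheeger, B.~Kleiner and A.~Naor. Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$. \emph{Acta Mathematica} 207, 2011.
\bibitem[EFW12]{EFW12} A.~Eskin, D.~Fisher and K.~Whyte. Coarse differentiation of quasi-isometries I: Spaces not quasi-isometric to Cayley graphs. \emph{Annals of Mathematics} 176, 2012.
\bibitem[ENSS98]{ENSS98} G.~Even, J.~Naor, B.~Schieber and M.~Sudan. Approximating minimum feedback sets and multicuts in directed graphs. \emph{Algorithmica} 20, 1998.
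\bibitem[HHWZ25]{HHWZ25} B.~Haeupler, R.~Hlad\'ik, S.~Wang and Z.~Zhang. Stronger directed low-diameter decompositions with sub-logarithmic diameter and separation. arXiv:2509.24565, 2025.
\bibitem[Li25]{Li25} J.~Li. Simpler and faster directed low-diameter decompositions. arXiv:2505.10244, 2025.
\bibitem[LR10]{LR10} J.~R.~Lee and P.~Raghavendra. Coarse differentiation and multi-flows in planar graphs. \emph{Discrete \& Computational Geometry} 43, 2010.
\bibitem[Sey95]{Sey95} P.~D.~Seymour. Packing directed circuits fractionally. \emph{Combinatorica} 15(2):281--288, 1995.
\end{thebibliography}

\end{document}
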